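# Kesten's Cauchy law for a fixed starting point, in every dimension and for every polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kesten proved in 1960–62 that the discrepancy of $x+n\alpha$ with respect to an interval is asymptotically Cauchy when both $\alpha$ and $x$ are random, and asked what happens when $x$ is fixed. We prove the Cauchy law for every fixed $x$. We do so on tori of all dimensions and for every fixed polytope, with an explicit scale and no arithmetic hypothesis. In higher dimensions the law was previously known only for randomly deformed boxes with a random starting point. We also find the limit law of the temporal distribution along a fixed orbit.

## 1. Introduction

For $f:\mathbb T^d\to\mathbb R$ and $x,\alpha\in\mathbb T^d=\mathbb R^d/\mathbb Z^d$, put
$$D_N(\alpha)=\sum_{n=1}^N f(x+n\alpha)-N\int f .$$

Paquette and Son [PS] start from the problem of describing the fluctuations of such a sum along one prescribed orbit. Their model case is $f=1_{[0,b)}$, $x=0$. Gaussian laws at a random time are known for quadratic rotations [Be1, ADDS], for substitutions with an eigenvalue of modulus one [PS], and for badly approximable rotations [BU]. These systems are self-similar or nearly so, and the rotations among them form a null set. We determine the fluctuations along a prescribed orbit for a typical frequency.

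### Previous results

* Kesten [K] proved that $D_N/\log N$ is asymptotically Cauchy if $(\alpha,x)$ is uniform on $\mathbb T^2$ and $f$ is the indicator of an interval or the sawtooth $\{y\}-\frac12$. Borda [Bo1] evaluated the scales as $1/(3\pi)$ and $1/(4\pi)$. Kesten asked whether $x$ can be fixed. This is recorded as open in [FK], [Bo1, §2] and [Bo2].
* Dolgopyat and Fayad [DF1] proved a Cauchy law for $D_N/(\log N)^d$ for boxes in $\mathbb T^d$. They randomize $\alpha$, $x$, the side lengths, and a linear deformation of the box. They ask whether the geometry and the starting point can be fixed, and what happens for other semialgebraic sets [DF2, §3.2].
* For fixed $x$, Dolgopyat and Sarig [DS1] proved a Cauchy law for the sawtooth when the time is also random. They note in [DS2] that they do not know how to apply their method to intervals. Borda [Bo1, Bo2] found limit laws for the maximum and minimum over time when $x=0$.

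### Results

We allow two classes of functions.

**(i)** Any $d\ge1$, and $f$ a finite real linear combination of functions $\sum_{\ell\in\mathbb Z^d}1_P(\cdot+\ell)$, where $P\subset\mathbb R^d$ is a convex polytope with nonempty interior.

**(ii)** $d=1$, and $f$ real and of bounded variation.

The scale is expressed through the corners of $f$. A *flag* $V$ is a chain of linear subspaces $V_1\subset\dots\subset V_d=\mathbb R^d$ with $\dim V_j=j$. For each flag fix an orthonormal basis with $V_j=\operatorname{span}(\mathbf n_1,\dots,\mathbf n_j)$.

A chain of faces $\{v\}=F_0\subset F_1\subset\dots\subset F_d=P$ is *parallel* to $V$ if each $F_j$ has direction space $V_j$. The inward unit normal of $F_{j-1}$ in $F_j$ is then $\epsilon_j\mathbf n_j$ with $\epsilon_j=\pm1$. Summing over these chains, define a signed measure on $\mathbb T^d$ by
$$\nu_V=\sum\epsilon_1\cdots\epsilon_d\,\delta_{v\bmod\mathbb Z^d}.$$
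Extend this linearly in case (i). Only finitely many $\nu_V$ are nonzero. In case (ii) there is one flag, with $\mathbf n_1=1$, and $\nu_V$ is the atomic part of $df$.

Let $B_j$ be the 1-periodic Bernoulli function. For $k\in\mathbb Z^d$ and $\theta\in\mathbb T$, set
$$\Psi_{V,k}(\theta)=\frac1{(d+1)!}\sum_v\nu_V(\{v\})\Big[B_{d+1}\big(k\cdot(x-v)\big)-B_{d+1}\big(k\cdot(x-v)+\theta\big)\Big].$$
For $k\neq0$ let $w(k)=\varphi(g)/g$, where $g=\gcd(k)$ and $\varphi$ is Euler's function. Let $\mathsf M$ denote the limit of the averages over nonzero $k\in[-H,H]^d$ as $H\to\infty$.

**Theorem 1.** *Let $f$ be as in (i) or (ii), and fix any $x\in\mathbb T^d$. Let $\alpha$ have any absolutely continuous distribution. Then*
$$\frac{D_N(\alpha)}{(\log N)^d}\Longrightarrow\sigma\,\mathcal C,\qquad 
\sigma=\frac{2^{d-1}\pi}{(d!)^2}\sum_V\mathsf M\Big[w(k)\int_0^1|\Psi_{V,k}(\theta)|\,d\theta\Big],$$
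*where $\mathcal C$ is a standard Cauchy variable. Moreover, $\sigma>0$ if and only if some $\nu_V$ is nonzero. This holds for every convex polytope whose vertices are distinct modulo $\mathbb Z^d$, and for every function in (ii) with a jump.*

This answers Kesten's question. It also answers the questions of Dolgopyat and Fayad for boxes, including axis-parallel ones, and for polytopes.

**Corollary 2.** *Let $\alpha$ be uniform on $[0,1]$. For every $b\in(0,1)$,*
$$\frac{\#\{1\le n\le N:\{n\alpha\}<b\}-Nb}{\log N}\Longrightarrow\frac{\mathcal C}{2\pi}.$$
*The sums $(\log N)^{-1}\sum_{n\le N}(\{x+n\alpha\}-\frac12)$ converge in law to $\mathcal C/(2\pi)$ if $x=0$, and to $\mathcal C/(4\pi)$ for every irrational $x$.*

Thus the scale at $x=0$ differs from Kesten's.

The statistic studied by Beck and by Paquette and Son is the temporal distribution. In our normalization it is
$$\mathcal H_N(\alpha)=\frac1N\sum_{n=1}^N\delta_{D_n(\alpha)/(\log N)^d}.$$
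Define a finite measure $\Lambda$ on $C(\mathbb T)$ by requiring, for continuous $H$,
$$\int H\,d\Lambda=\frac{2^{d-1}}{(d!)^2}\sum_V\mathsf M\big[w(k)H(\Psi_{V,k})\big].\tag{1}$$
Let $(z_i,\Psi_i)$ be a Poisson process on $\mathbb R\times C(\mathbb T)$ with intensity $dz\otimes\Lambda$. Let $U_i$ be independent and uniform on $\mathbb T$. Let $\mathcal H_\infty$ be the conditional law, given the Poisson process, of
$$\lim_{A\to\infty}\sum_{|z_i|\le A}\frac{\Psi_i(U_i)}{z_i}.\tag{2}$$

**Theorem 3.** *Under the hypotheses of Theorem 1, the random probability measure $\mathcal H_N(\alpha)$ converges in law to $\mathcal H_\infty$. If $\sigma>0$, then for almost every $\alpha$ no temporal central limit theorem holds along the orbit of $x$, whatever the centering and scaling.*

For piecewise smooth functions on the circle, the last assertion was known [DS2, FH]. Limits of temporal distributions for the sawtooth were studied in [DS1].

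### Method

As in [K] and [DF1], we reduce to a sum over rare resonances and show that these are Poisson. A random $x$ makes the Fourier modes orthogonal, and the random deformation in [DF1] gives access to mixing on the space of lattices. Neither is available here.

Section 3 recovers orthogonality by using a cutoff whose spectrum lies in an annulus. Section 4 proves the Poisson law directly. It uses the fact that the strength and the phase of a resonance depend on $\alpha$ at two different scales.

Poisson summation was used for Kronecker sequences by Beck [Be2]. The measures $\nu_V$ are versions of Hadwiger's invariants, whose relation to Fourier transforms is used in [LL]. The overlap bound (10) follows Duffin and Schaeffer [DuS]. All estimates are proved below from textbook facts.

**Conventions.** Replacing $f$ by $f(x+\cdot)$, we assume $x=0$. We write $e(t)=e^{2\pi it}$ and $L=\log N$, and take $N$ large. The symbols $\mathbb P$, $\mathbb E$ and $\|\cdot\|_p$ refer to uniform $\alpha$. Frequencies $k$ in sums are nonzero. The Fourier series of $B_{d+1}$ gives
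$$\Psi_{V,k}(\theta)=\sum_{m\ne0}\hat\nu_V(mk)\,\frac{e(m\theta)-1}{(2\pi im)^{d+1}}.\tag{3}$$

## 2. Fourier coefficients

Let $\mathcal V$ be the finite set of flags parallel to face chains of the polytopes defining $f$. In case (ii) it consists of the single flag. With $\pi_{V_j}$ the orthogonal projection, put
$$r_V(k)=\prod_{j=1}^d\max(1,|\pi_{V_j}k|),\qquad r(k)=\min_{V\in\mathcal V}r_V(k).$$
For $d=1$ this is just $r(k)=|k|$. In general $r$ is even, and for $|k|\ge1$ and real $t\ge1$,
$$|k|\le r(k),\qquad t\,r(k)\le r(tk)\le t^d\,r(k).\tag{4}$$
The *weight* of a set $S$ of frequencies is
$$W(S)=\sum_{k\in S}\frac1{R_k},\qquad\text{where } R_k=L^d\,r(k).$$
Given $V$, write $\xi_j=k\cdot\mathbf n_j$ and
$$\Gamma_V=\{k:\ |\xi_1|\ge L,\ \ |\xi_j|\ge L|\xi_{j-1}|\ \text{ for }2\le j\le d\}.$$
A function on $\mathbb Z^d$ is *almost periodic* if it is a uniform limit of trigonometric polynomials.

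**Lemma 4.**

**(a)** *We have $|\hat f(k)|\ll1/r(k)$ and $\#\{k:r(k)\le R\}\ll R\log^{d-1}(2R)$ for $R\ge1$. Hence $W\{r\le N^2\}\ll1$ and $W\{NL^{-C}\le r\le NL\}\ll_C(\log L)/L$.*

**(b)** *The sets $\Gamma_V$ are disjoint, and $W(\{r\le N\}\setminus\bigcup_V\Gamma_V)\to0$. On $\Gamma_V$ we have $r(k)=(1+O(1/L))|\xi_1\cdots\xi_d|$.*

**(c)** *For each fixed integer $m\ne0$,*
$$\sum_{k\in\Gamma_V,\ r(k)\le N}\Big|\hat f(mk)-\frac{\hat\nu_V(mk)}{(2\pi im)^d\,\xi_1\cdots\xi_d}\Big|=o(L^d).$$

**(d)** *Let $a$ be almost periodic, or $w$ times an almost periodic function. Then $\mathsf M[a]$ exists, and for each orthant $O$ in the coordinates $\xi$,*
$$\sum_{k\in\Gamma_V\cap O,\ r(k)\le N}\frac{a(k)}{R_k}\longrightarrow\frac{\mathsf M[a]}{(d!)^2}.$$

*Proof.* (a) For a face $F$, let $I_F(k)=\int_Fe(-k\cdot y)\,dy$, and let $\pi_F$ be the projection onto its direction space. If $\pi_Fk\ne0$, the divergence theorem gives
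$$I_F(k)=\sum_{G\text{ facet of }F}\frac{k\cdot\mathbf n_G}{2\pi i\,|\pi_Fk|^2}\,I_G(k),\tag{5}$$
where $\mathbf n_G$ is the inward normal. Iterate this, stopping with the bound $I_F\ll1$ as soon as $|\pi_Fk|\le1$. This gives $|\hat f|\ll\sum_V1/r_V\ll1/r$. In case (ii) the bound is classical.

Put $m_j=1+\lfloor|\xi_j|\rfloor$. Each tuple $(m_j)$ comes from $O(1)$ lattice points, and $r_V(k)\gg\prod_j\max(m_1,\dots,m_j)$. The count now follows from $\#\{m_1\cdots m_d\le R\}\ll R\log^{d-1}(2R)$.

(b) If $k\notin\Gamma_V$, then $m_j\le2Lm_{j-1}$ for some $j$, where $m_0=1$. Summing $1/\max(m_{j-1},m_j)$ over such $m_j$ gives $O(\log L)$. Each other coordinate contributes $O(L)$. Hence $\sum_{k\notin\Gamma_V,\,|k|\le N}1/r_V(k)\ll L^{d-1}\log L$, which proves the weight bound.

Let $k\in\Gamma_V$ and $V'\in\mathcal V$. For each $j$, let $i$ be the largest index with $\pi_{V'_j}\mathbf n_i\ne0$. Then $|\pi_{V'_j}k|\gg|\xi_i|$. Also $V'_j\subset V_i$, so $i\ge j$, with equality only if $V'_j=V_j$. Thus $r_{V'}(k)\gg L\,r_V(k)$ for $V'\ne V$. This gives disjointness, and $r=r_V=(1+O(1/L))|\xi_1\cdots\xi_d|$ on $\Gamma_V$.

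(c) In case (i), iterate (5) down to the vertices for $k\in\Gamma_V$. Chains not parallel to $V$ contribute $O(1/(Lr(k)))$. A chain parallel to $V$ contributes
$$e(-k\cdot v)\prod_{j=1}^d\frac{\epsilon_j\xi_j}{2\pi i(\xi_1^2+\dots+\xi_j^2)}=\frac{\epsilon_1\cdots\epsilon_d\,e(-k\cdot v)+O(1/L)}{(2\pi i)^d\,\xi_1\cdots\xi_d}.$$
Apply this at $mk$, which also lies in $\Gamma_V$.

In case (ii), $2\pi ik\hat f(k)-\hat\nu_V(k)$ is the Fourier transform of a measure without atoms. Its modulus has mean zero by Wiener's lemma, and partial summation gives (c).

(d) Let $a$ be almost periodic. Partition $\mathbb Z^d$ into cubes of a fixed side, so large that the average of $a$ on each cube is within $\varepsilon$ of $\mathsf M[a]$. On a cube meeting $\Gamma_V$, each $\xi_j$ is constant up to a factor $1+o(1)$. On cubes cut by the boundary of the summation region, one defining inequality is an equality up to a factor 2, so these cubes have total weight $O(1/L)$.

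We may therefore compare the sum with the integral of $L^{-d}|\xi_1\cdots\xi_d|^{-1}$. In the variables $t_j=L^{-1}\log|\xi_j|$, this integral tends to
$$\operatorname{vol}\{0<t_1<\dots<t_d,\ t_1+\dots+t_d<1\}=(d!)^{-2}.$$

Finally, $w(k)=\sum_{c\mid k}\mu(c)/c$, where $c\mid k$ means that $c$ divides every coordinate. By (4),
$$W\{k:\ r(k)\le N,\ c\mid k\}\ll1/c.\tag{6}$$
So the terms $c>C$ contribute $O(1/C)$, both to our sum and to the ordinary averages. The terms $c\le C$ form a periodic function, and the first case applies to its product with any almost periodic function. ∎

The function $\Psi_{V,k}\in C(\mathbb T)$ depends continuously on the point $(k\cdot v)_v$ of a compact product of circles. So these functions lie in a compact set, and $H(\Psi_{V,k})$ is almost periodic for continuous $H$. By (d) and the Riesz representation theorem, (1) defines a finite measure with compact support.

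## 3. Reduction to resonances

Let $\mathcal Z$ be the set of $k$ with $r(k)\le N$ whose first nonzero coordinate is positive. A star on a sum restricts it to $k\in\mathcal Z$ and $p\in\mathbb Z$ with $(k,p)$ primitive in $\mathbb Z^{d+1}$. In sums over $(k,p)$ we write
$$\delta=k\cdot\alpha-p,\qquad z=R_k\delta .$$
For fixed $k$ and integrable $H$, Möbius inversion gives
$$\sum_p^*H(\delta)=\sum_{c\mid k}\mu(c)\sum_{p\in\mathbb Z}H\Big(c\big(\tfrac kc\cdot\alpha-p\big)\Big),\qquad\mathbb E\sum_p^*H(\delta)=w(k)\int_{\mathbb R}H.\tag{7}$$
Without the star, the expectation is $\int H$.

Fix a smooth even probability density $\kappa$ supported in $\frac12\le|t|\le1$. Put $\chi(u)=\int\kappa(t)e(tu)\,dt$. This is a real even Schwartz function with $|\chi|\le\chi(0)=1$.

For $0<\varepsilon<1$, choose an even continuous $\beta_\varepsilon:\mathbb R\to[0,1]$ with compact support in $\mathbb R\setminus\{0\}$, equal to 1 on $\varepsilon\le|z|\le\varepsilon^{-2}$. Define
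$$\zeta_\varepsilon(z)=\frac{\beta_\varepsilon(z)\chi(\varepsilon z)}z,\qquad
\Phi_k(\theta)=r(k)\sum_{m\ne0}\hat f(mk)\frac{e(m\theta)-1}{2\pi im},$$
$$Y_T=\sum_{k,p}^*\zeta_\varepsilon(z)\,\Phi_k(Tk\cdot\alpha).$$
The $m$-th term of $\Phi_k$ is $O(m^{-2})$ uniformly in $k$. So the real functions $\Phi_k$ are uniformly bounded and equicontinuous.

**Proposition 5.** *With an implied constant independent of $\varepsilon$,*
$$\limsup_{N\to\infty}\ \max_{N/L\le T\le N}\ \mathbb E\min\big(1,|L^{-d}D_T-Y_T|\big)\ll\sqrt\varepsilon .$$

The main cancellation comes from the next lemma. Put $N_0=NL^{-d-2}$.

**Lemma 6.** *Let $0<y\le L^d$, and let $\tau=0$ or $|\tau|\ge N/L$. If $|c_k|\le1$ and $c_k=0$ for $r(k)>N_0$, then*
$$\Big\|\sum_{k,p}^*c_k\,e(\tau\delta)\,\chi'(y\,r(k)\delta)\Big\|_2\ll L^{d/2}\big(y^{-1/2}+y^{-1}\big).$$

*Proof.* Write $k=aq$ with $a\ge1$ and $q\in\mathcal Z$ primitive in $\mathbb Z^d$. The sum over $p$ is a 1-periodic function $g_{a,q}$ of the uniform variable $\theta=q\cdot\alpha$. Its frequencies $n$ lie in $a(\tau+y\,r(aq)\operatorname{supp}\kappa)$. Since $2yN_0\le N/L$, they satisfy
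$$|n|\in[\tfrac12,1]\,a\,y\,r(aq)\ \ \text{ if }\tau=0,\qquad|n|\in[\tfrac12,\tfrac32]\,a|\tau|\ \ \text{ if }\tau\neq0.$$
In particular $n\ne0$, so functions with different $q$ are orthogonal. Also $g_{a,q}\perp g_{b,q}$ for $b\ge4a$. Up to a constant factor, it therefore suffices to add the squared norms of the blocks $Q\le a<2Q$, over all $q$ and all powers of two $Q$ with $r_0:=r(Qq)\le N_0$.

Such a block is bounded pointwise by a constant times
$$H(\theta)=\sum_{p/a}\big(1+y\,r_0Q\,|\theta-p/a|\big)^{-2},$$
summed over reduced fractions with $Q\le a<2Q$. These fractions are $(2Q)^{-2}$-separated, and $r_0\ge Q$. Hence
$$\sup H\ll1+\frac1y,\qquad\int_0^1H\ll\frac Q{y\,r_0}\ll\frac1y\sum_{Q\le a<2Q}\frac1{r(aq)}.$$
Multiply these two bounds and sum over the blocks, using Lemma 4(a). ∎

*Proof of Proposition 5.* We start from the identity
$$D_T=\sum_k\hat f(k)\sum_{n=1}^Te(nk\cdot\alpha)\quad\text{in }L^2 .$$

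**Step 1: smoothing in time.** For $r(k)\le TL/2$, put $R=r(k)/L$ and replace $1_{[1,T]}(n)$ by $\phi_R(n)$, where $\phi_R=1_{[0,T]}*R^{-1}\kappa(\cdot/R)$. The two agree unless $|n|\le R$ or $|n-T|\le R$, and $\phi_R(0)=\frac12$. Let
$$K(\delta)=\int_0^Te(t\delta)\,dt=\frac{e(T\delta)-1}{2\pi i\delta}.$$
Poisson summation gives
$$D_T=\sum_{r(k)\le TL/2}\hat f(k)\sum_{p\in\mathbb Z}K(\delta)\,\chi\Big(\frac{r(k)\delta}L\Big)-\frac12\sum_{r(k)\le TL/2}\hat f(k)+\mathcal E_1+\mathcal E_2.\tag{8}$$
Each $\mathcal E_i$ has the form $\sum c(n,k)e(nk\cdot\alpha)$ with $|c(n,k)|\ll1/r(k)$, over the following ranges.

* In $\mathcal E_1$ we have $0<|n|\le\min(N,2r(k)/L)$. This includes all terms with $r(k)>TL/2$.
* In $\mathcal E_2$ we have $r(k)\le TL/2$ and $|n-T|\le r(k)/L$.

The constant term in (8) is $o(L^d)$. Indeed, by Lemma 4(a)–(c), the sum $L^{-d}\sum\hat f(k)$ equals
$$(2\pi i)^{-d}\sum_V\ \sum_{k\in\Gamma_V,\ r(k)\le N}\operatorname{sgn}(\xi_1\cdots\xi_d)\frac{\hat\nu_V(k)}{R_k}+o(1),$$
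and by Lemma 4(d) the orthants cancel in the limit.

By Parseval, $\|\mathcal E_i\|_2^2\ll\sum_{nk=n'k'}1/(r(k)r(k'))$. Up to signs and symmetry, the solutions of $nk=n'k'$ are
$$n=bj,\quad n'=aj,\quad k=a\ell,\quad k'=b\ell,$$
with $1\le a\le b\le2N$, $j\ge1$ and $\ell\in\mathbb Z^d\setminus\{0\}$.

For $\mathcal E_1$ there are at most $b^{-1}\min(N,2r(a\ell)/L)$ choices of $j$. By (4) and Lemma 4(a),
$$\|\mathcal E_1\|_2^2\ll\sum_{a\le b\le2N}\frac1{b^2}\sum_\ell\frac1{r(\ell)}\min\Big(\frac N{r(\ell)},\frac1L\Big)\ll L\cdot L^{d-1}.$$
For $\mathcal E_2$ we have $n,n'\in[T/2,3T/2]$, so $b\le3a$. There are at most $1+2r(a\ell)/(Lb)$ choices of $j$. Hence
$$\|\mathcal E_2\|_2^2\ll\sum_{a\le b\le2N}\frac1{b^2}\sum_{r(\ell)\le NL}\Big(\frac1{r(\ell)^2}+\frac1{L\,r(\ell)}\Big)\ll L^d.$$
So both errors are $O(L^{d/2})$ in $L^2$.

**Step 2: the top frequencies.** We have $|K(\delta)|\le\min(T,1/|\delta|)$. For $N_0<r(k)\le TL/2$ this gives $\int|K(\delta)\chi(r(k)\delta/L)|\,d\delta\ll\log L$. By Lemma 4(a), these $k$ contribute $O(L^{d-1}\log^2L)$ in $L^1$ to the first sum in (8).

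Write each remaining pair as an integer multiple of a primitive pair. The sum becomes
$$\sum_{m\ne0}\ \sum^*_{k,p:\ r(mk)\le N_0}\hat f(mk)\,K(m\delta)\,\chi\big(y_{m,k}\,r(k)\delta\big),\qquad y_{m,k}=\frac{|m|\,r(mk)}{L\,r(k)}.\tag{9}$$
By (4), $1/L\le y_{m,k}\le|m|^{d+1}/L$.

**Step 3: large multiples.** Outside a set of measure $O(1/L)$, we have $r(k)|\delta|\ge L^{-d-1}$ for all $k\in\mathcal Z$ and all $p$. A term of (9) is
$$\ll\frac1{m^2\,r(k)|\delta|\,\big(1+r(k)|\delta|/L\big)}.$$
Its integral over that range of $\delta$ is $O(\log L/(m^2r(k)))$. So, off the exceptional set, the terms with $|m|>\sqrt L$ have $L^1$ norm $O(L^{d-1/2}\log L)$. We discard them.

**Step 4: narrowing the cutoff.** For $|m|\le\sqrt L$ we have $y_{m,k}\le L^{(d-1)/2}<\varepsilon L^d$. Replace $y_{m,k}$ by $\varepsilon L^d$ in (9). By the fundamental theorem of calculus, the $m$-th inner sum changes by
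$$\frac1{2\pi im^2}\int_{1/L}^{\varepsilon L^d}\sum_{k,p}^*c_k(y)\big(e(mT\delta)-1\big)\chi'(y\,r(k)\delta)\,dy,$$
where $c_k(y)=m\,r(k)\hat f(mk)\,1\{r(mk)\le N_0,\ y\ge y_{m,k}\}$ is uniformly bounded. Apply Lemma 6 with $\tau=mT$ and with $\tau=0$. The total change has $L^2$ norm
$$\ll L^{d/2}\int_{1/L}^{\varepsilon L^d}\big(y^{-1/2}+y^{-1}\big)\,dy\ll\sqrt\varepsilon\,L^d+L^{d/2}\log L.$$

**Step 5: conclusion.** After division by $L^d$, what remains is
$$\sum_{k,p}^*\frac{\chi(\varepsilon z)}z\,\tilde\Phi_k(Tk\cdot\alpha),$$
where $\tilde\Phi_k$ is the series for $\Phi_k$ restricted to $|m|\le\sqrt L$ and $r(mk)\le N_0$.

A term with $|z|<\varepsilon$ exists with probability $O(\varepsilon)$. By (7), the terms with $|z|>\varepsilon^{-2}$ have $L^1$ norm $\ll\int_{\varepsilon^{-2}}^\infty dz/(\varepsilon z^2)=\varepsilon$. So we may insert $\beta_\varepsilon(z)$ at a cost $O(\varepsilon)$.

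Finally, $\sup|\tilde\Phi_k-\Phi_k|\ll L^{-1/2}$ when $r(k)\le N_0L^{-d/2}$, and the other $k\in\mathcal Z$ have weight $o(1)$. Replacing $\tilde\Phi_k$ by $\Phi_k$ therefore costs $o(1)$ in $L^1$, and gives $Y_T$. ∎

## 4. The resonances are Poisson

Fix $s\ge1$. A sequence $\mathbf T=\mathbf T(N)\in\{1,\dots,N\}^s$ is *separated* if, for each $\mathbf m\in\mathbb Z^s\setminus\{0\}$, we have $|\mathbf m\cdot\mathbf T|\ge N/L$ for all large $N$. Theorem 1 needs only $s=1$ and $\mathbf T=N$.

**Proposition 7.** *Let $\mathbf T$ be separated and let $A>0$. Let $G_k:\mathbb R\times\mathbb T^s\to\mathbb C$ be a uniformly equicontinuous family with $|1+G_k|\le1$ and $G_k(z,\cdot)=0$ for $|z|\ge A$. Put*
$$X_k=\sum_p^*G_k\big(z,(k\cdot\alpha)\mathbf T\big),\qquad I_k=\frac{w(k)}{R_k}\iint G_k(z,\theta)\,dz\,d\theta.$$
*Then, for every continuous probability density $\rho$ on $\mathbb T^d$,*
$$\mathbb E\Big[\rho\prod_{k\in\mathcal Z}(1+X_k)\Big]-\exp\sum_{k\in\mathcal Z}I_k\longrightarrow0.$$

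In this section implied constants may depend on $A$ and $\rho$.

### 4.1 Pairs of resonances

Let $E_k$ be the event that $|z|\le A$ for some $p$ with $(k,p)$ primitive. Such a $p$ is unique, since $R_k\ge L^d$. For distinct $k,l\in\mathcal Z$,
$$\mathbb P(E_k)\le\frac{2A}{R_k},\qquad\mathbb P(E_k\cap E_l)\le\frac{8A^2}{R_kR_l}.\tag{10}$$

The first bound is clear. So is the second if $k$ and $l$ are not parallel, because $(k\cdot\alpha,l\cdot\alpha)$ is then uniform on $\mathbb T^2$.

Otherwise $k=aq$ and $l=bq$, with $q$ primitive and $a\ne b$. On $E_k\cap E_l$, the point $q\cdot\alpha$ is within $\epsilon_1=A/(aR_k)$ of a reduced fraction $p/a$, and within $\epsilon_2=A/(bR_l)$ of a reduced fraction $p'/b$. This forces
$$0<|pb-p'a|\le2ab\max(\epsilon_1,\epsilon_2).$$
The integer $pb-p'a$ is a multiple of $\gcd(a,b)$, and each multiple arises from $\gcd(a,b)$ pairs with $0\le p<a$. So there are at most $4ab\max(\epsilon_1,\epsilon_2)$ such pairs. Each contributes length at most $2\min(\epsilon_1,\epsilon_2)$, which proves (10).

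### 4.2 Two scales

Define $0\le u_1(k)\le u_2(k)\le2$ by
$$N^{u_1(k)}=r(k)|k|,\qquad N^{u_2(k)}=N|k|.$$
Up to logarithms, $z$ is determined by $\alpha$ to precision $N^{-u_1}$, and the phase $(k\cdot\alpha)\mathbf T$ by $\alpha$ to precision $N^{-u_2}$.

For every interval $J$,
$$\limsup_{N\to\infty}W\{k\in\mathcal Z:\ u_1(k)\in J\text{ or }u_2(k)\in J\}\ll|J|.\tag{11}$$
Indeed, by Lemma 4(b) we may restrict to $\Gamma_V$, where $r(k)\asymp|\xi_1\cdots\xi_d|$ and $|k|\asymp|\xi_d|$. Given $\xi_1,\dots,\xi_{d-1}$, either condition confines $\log|\xi_d|$ to an interval of length at most $|J|L+O(1)$.

Let $\bar G_k(z)=\int G_k(z,\theta)\,d\theta$ and $\bar X_k=\sum_p^*\bar G_k(z)$. By (7), $\mathbb E\bar X_k=I_k$. For $t\ge0$ set
$$X_k^t=\begin{cases}I_k,&t\le u_1(k),\\ \bar X_k,&u_1(k)<t\le u_2(k),\\ X_k,&u_2(k)<t,\end{cases}\qquad\quad\Pi_t=\prod_{k\in\mathcal Z}(1+X_k^t).$$
By convexity $|1+X_k^t|\le1$. Also $|X_k^t|\ll1_{E_k}+1/R_k$.

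The product in Proposition 7 is $\Pi_3$. At the other end, $\Pi_0=\exp\sum I_k+o(1)$, because $\max|I_k|\to0$ and $\sum|I_k|\ll1$. We show that $\mathbb E[\rho\,\Pi_t]$ is asymptotically constant in $t$.

Fix $0<t<3$ and $\eta>0$. Let $F$ be the Fejér kernel on $\mathbb T^d$ of order $\lceil N^t\rceil$, and let $h$ have density $F$ and be independent of $\alpha$. We use three standard facts:

* $\hat F$ is supported on frequencies $|\ell|\ll N^t$;
* $\mathbb P(|h|>N^{-t+\gamma})\to0$ for every $\gamma>0$;
* $\|F(\cdot+h_0)-F\|_1\ll N^t|h_0|$, by Bernstein's inequality.

The next two lemmas say that a shift by $h$ preserves the state at scale $t$ and averages out the next increment.

**Lemma 8.** $\ \mathbb E\sum_{k\in\mathcal Z}|X_k^t(\alpha+h)-X_k^t(\alpha)|\to0$.

*Proof.* Fix $\gamma>0$. For each value of $h$, the expectation over $\alpha$ is $O(1)$. So we may assume $|h|\le N^{-t+\gamma/2}$. By (11), the $k$ with $u_1$ or $u_2$ within $\gamma$ of $t$ contribute $O(\gamma)+o(1)$.

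Consider the other $k$. If $u_1>t$, then $X_k^t$ is constant. If $u_1<t-\gamma$, the shift changes $z$ by at most $L^dN^{-\gamma/2}$. The phase enters only if $u_2<t-\gamma$, and then it changes by $O(N^{-\gamma/2})$. By equicontinuity, the $k$-th term is $o(1)\,(1_{E_k}(\alpha)+1_{E_k}(\alpha+h))$, uniformly in $k$. Sum over $k$ and let $\gamma\to0$. ∎

**Lemma 9.** *Let $\Delta=\sum_{k\in\mathcal Z}(X_k^{t+\eta}-X_k^t)$. Then $\|\Delta*F\|_1\to0$.*

*Proof.* We have
$$\Delta=\sum_{t\le u_1(k)<t+\eta}(\bar X_k-I_k)+\sum_{t\le u_2(k)<t+\eta}(X_k-\bar X_k).$$
Fix $\gamma>0$. Discard the $k$ with $u_1$ or $u_2$ in $[t,t+\gamma]$, and those with $r(k)>N^{1-\gamma}$. By (11) and Lemma 4(a), this costs $O(\gamma)+o(1)$ in $L^1$.

*The first sum.* Expand $\bar X_k$ by (7). The term with divisor $c$ has frequencies $nk/c$, $n\in\mathbb Z$, with coefficients $O(1/(cR_k))$. The terms with $n=0$ add up to $I_k$. After convolution with $F$, only $O(cN^t/|k|)$ nonzero values of $n$ survive.

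For fixed $c$, a surviving frequency has $N^{o(1)}$ representations as $nk/c$, by the divisor bound. Also $R_k|k|\ge N^{t+\gamma}$. By Parseval and (6), the contribution of $c$ has squared $L^2$ norm at most
$$N^{o(1)}\sum_{k:\ c\mid k}\frac{cN^t}{|k|}\cdot\frac1{c^2R_k^2}\le\frac{N^{-\gamma+o(1)}}c\sum_{k:\ c\mid k}\frac1{R_k}\le\frac{N^{-\gamma+o(1)}}{c^2}.$$
Summing the norms over $c\le N$ gives $N^{-\gamma/2+o(1)}\to0$.

*The second sum.* Replace $G_k$ by a Fejér mean in $\theta$. By equicontinuity, its order can be fixed independently of $k$ and $N$ so that the uniform error is at most $\gamma$. This costs $O(\gamma)$ in $L^1$. It turns $X_k-\bar X_k$ into a sum of functions
$$Y(\alpha)=e(\tau k\cdot\alpha)\sum_p^*g_{k,\mathbf m}(z),\qquad\tau=\mathbf m\cdot\mathbf T,$$
over a fixed finite set of $\mathbf m\ne0$. The $g_{k,\mathbf m}$ are uniformly bounded, uniformly equicontinuous and supported in $[-A,A]$. By separation, $|\tau|\ge N/L$.

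Let $h_0=k/(2\tau|k|^2)$. Translation by $h_0$ reverses the sign of the exponential, and moves $z$ by $R_k/(2|\tau|)\le L^{d+1}N^{-\gamma}$. Hence $\|Y+Y(\cdot+h_0)\|_1=o(1/R_k)$. Also $N^t|h_0|\le LN^{t-u_2(k)}\le LN^{-\gamma}$. The identity
$$2\,Y*F=\big(Y+Y(\cdot+h_0)\big)*F+Y*\big(F-F(\cdot+h_0)\big)$$
now gives $\|Y*F\|_1=o(1/R_k)$, uniformly in $k$. Sum over $k$ and let $\gamma\to0$. ∎

### 4.3 Proof of Proposition 7

Let $S$ be the set of $k\in\mathcal Z$ with $u_1(k)$ or $u_2(k)$ in $[t,t+\eta)$. Put $\Pi'=\prod_{k\in\mathcal Z\setminus S}(1+X_k^t)$.

If complex numbers $a_k$ satisfy $|1+a_k|\le1$, then telescoping twice gives
$$\Big|\prod(1+a_k)-1-\sum a_k\Big|\le\sum_{k\ne l}|a_k||a_l|.$$
Apply this to the products over $S$ at $t$ and at $t+\eta$. With (10), we get
$$\mathbb E\,|\Pi_{t+\eta}-\Pi_t-\Pi'\Delta|\ll W(S)^2 .$$
The bounds (10) also give $\|\Delta\|_2\ll1$.

By Lemma 8 and the continuity of $\rho$, the bounded random variable $(\rho\Pi')(\alpha+h)-(\rho\Pi')(\alpha)$ tends to zero in $L^1$, and hence in $L^2$. Translation invariance, Cauchy–Schwarz and Lemma 9 now give
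$$\mathbb E[\rho\,\Pi'\Delta]=\mathbb E\big[(\rho\Pi')(\alpha+h)\,\Delta(\alpha+h)\big]=\mathbb E\big[\rho\,\Pi'\cdot(\Delta*F)\big]+o(1)=o(1).$$
By (11) we conclude that
$$\limsup_{N\to\infty}\big|\mathbb E[\rho\,(\Pi_{t+\eta}-\Pi_t)]\big|\ll\eta^2,$$
with a constant independent of $t$ and $\eta$.

For the initial step, (10) and (11) give $\limsup\mathbb E|\Pi_\eta-\Pi_0|\ll\eta$ directly. Choose $\eta$ with $3/\eta$ an integer, and sum over $t=0,\eta,\dots,3-\eta$. We obtain $\limsup|\mathbb E[\rho(\Pi_3-\Pi_0)]|\ll\eta$. Let $\eta\to0$. ∎

## 5. Proofs of the main results

For $\lambda\in\mathbb R^s$ and $\Phi\in C(\mathbb T)$, put
$$H_\lambda(\Phi)=\int_{\mathbb T^s}\Big|\sum_{j=1}^s\lambda_j\Phi(\theta_j)\Big|\,d\theta .$$

**Proposition 10.** *For every separated $\mathbf T$ and every probability density $\rho$,*
$$\mathbb E\Big[\rho\exp\Big(i\sum_j\lambda_jL^{-d}D_{T_j}\Big)\Big]\longrightarrow\exp\Big(-\pi\int H_\lambda\,d\Lambda\Big).\tag{12}$$

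*Proof.* By approximation in $L^1$, we may assume that $\rho$ is continuous. Apply Proposition 7 to
$$G_k(z,\theta)=\exp\Big(i\zeta_\varepsilon(z)\sum_j\lambda_j\Phi_k(\theta_j)\Big)-1.$$
Then $\prod_k(1+X_k)=\exp(i\sum_j\lambda_jY_{T_j})$.

The function $\zeta_\varepsilon$ is odd, satisfies $|\zeta_\varepsilon(z)|\le1/|z|$, and tends to $1/z$ as $\varepsilon\to0$. By dominated convergence, uniformly for bounded real $b$,
$$\int_{\mathbb R}\big(e^{ib\zeta_\varepsilon(z)}-1\big)\,dz\longrightarrow\int_{\mathbb R}\big(\cos(b/z)-1\big)\,dz=-\pi|b|.$$
Use Proposition 5, and let $N\to\infty$ and then $\varepsilon\to0$. It follows that the left side of (12) equals
$$\exp\Big(-\pi\sum_{k\in\mathcal Z}\frac{w(k)}{R_k}H_\lambda(\Phi_k)\Big)+o(1).$$

Since $\Phi_{-k}(\theta)=-\Phi_k(-\theta)$, the sum over $\mathcal Z$ is half the sum over all $k$ with $r(k)\le N$. By (3), Lemma 4(b),(c), and the uniform bound $O(m^{-2})$ on the terms of both series,
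$$\sum_{k\in\Gamma_V,\ r(k)\le N}\frac1{R_k}\sup_\theta\big|\Phi_k(\theta)-\operatorname{sgn}(\xi_1\cdots\xi_d)\Psi_{V,k}(\theta)\big|\longrightarrow0.$$
The functional $H_\lambda$ is even and Lipschitz, and the frequencies outside $\bigcup\Gamma_V$ have weight $o(1)$. Lemma 4(d), summed over the $2^d$ orthants and over $V$, shows that the sum in the exponent tends to $\int H_\lambda\,d\Lambda$. ∎

**Proof of Theorem 1.** Take $s=1$ and $\mathbf T=N$. The limit in (12) is $e^{-\sigma|\lambda|}$, the characteristic function of $\sigma\mathcal C$.

If all $\nu_V$ vanish, then $\sigma=0$. Suppose $\nu_V\ne0$. By (3), the nonnegative almost periodic function $k\mapsto\int|\Psi_{V,k}|$ is not identically zero. So it exceeds a positive constant on a set of positive lower density. The function $1/w(k)=\sum_{c\mid k}\mu(c)^2/\varphi(c)$ has bounded averages, so $\{w<\varepsilon\}$ has upper density $O(\varepsilon)$. Hence $\sigma>0$.

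A face chain of a convex polytope is determined by its vertex and its flag, since $F_j=P\cap(v+V_j)$. So if the vertices are distinct modulo $\mathbb Z^d$, no cancellation occurs in $\nu_V$. ∎

**Proof of Corollary 2.** For $d=1$ we have $\sigma=\pi\,\mathsf M[w(k)\int|\Psi_k|]$. For almost periodic $a$,
$$\mathsf M[w(k)a(k)]=\sum_{c\ge1}\frac{\mu(c)}{c^2}\,\mathsf M[a(ck)].$$
In particular $\mathsf M[w]=6/\pi^2$.

For $f=1_{[0,b)}$ and $x=0$, we get $\Psi_k(\theta)=\min(\theta,u)-\theta u$ on $[0,1]$, where $u=\{kb\}$. Thus $\int|\Psi_k|=\frac1{12}-\frac12B_2(kb)$. If $b$ is irrational, then $\mathsf M[w(k)B_2(kb)]=0$. If $b$ has denominator $q>1$, then
$$\mathsf M[w(k)B_2(kb)]=\frac1{6q^2}\sum_{c\ge1}\frac{\mu(c)\gcd(c,q)^2}{c^2}=0,$$
because the Euler factor at any prime dividing $q$ vanishes. In both cases $\sigma=\pi\cdot\frac6{\pi^2}\cdot\frac1{12}=\frac1{2\pi}$.

For the sawtooth, $\Psi_k(\theta)=\frac12\big(B_2(kx+\theta)-B_2(kx)\big)$. If $x=0$, then $\int|\Psi_k|=\frac1{12}$, and again $\sigma=\frac1{2\pi}$. If $x$ is irrational, then
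$$\sigma=\frac3\pi\int_0^1\!\!\int_0^1|B_2(u)-B_2(\theta)|\,du\,d\theta=\frac3\pi\cdot\frac1{12}=\frac1{4\pi}.\qquad∎$$

**Proof of Theorem 3.** In (2) there are finitely many terms with $|z_i|\le1$. The remaining sums form an $L^2$-bounded martingale in $A$, so the limit exists almost surely. Take $s$ copies of (2) with the same Poisson points and independent variables $U_i$. By Campbell's formula, their joint characteristic function is the right side of (12).

Consider the vectors $\mathbf T\in\{1,\dots,N\}^s$ with $|\mathbf m\cdot\mathbf T|\ge N/L$ for all $0<|\mathbf m|\le\log L$. Their proportion is $1-O((\log L)^s/L)$. Every sequence of such vectors is separated, so (12) holds uniformly over them. Hence (12) also holds for independent uniform times $T_1,\dots,T_s$. For bounded continuous $\phi_1,\dots,\phi_s$, this gives
$$\mathbb E\Big[\rho\prod_j\int\phi_j\,d\mathcal H_N\Big]\longrightarrow\mathbb E\prod_j\int\phi_j\,d\mathcal H_\infty .$$
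The case $s=1$ gives tightness, and these mixed moments determine the law of a random probability measure. So $\mathcal H_N\Rightarrow\mathcal H_\infty$.

Now let $\sigma>0$, and let $\mathcal G$ be the closed set of Gaussian laws, including point masses. Almost surely some $\Psi_i$ is nonzero, and hence nonconstant, since $\Psi_i(0)=0$. So $\mathcal H_\infty$ has a nondegenerate convolution factor with compact support. By Cramér's decomposition theorem, $\mathcal H_\infty\notin\mathcal G$ almost surely.

Let $E$ be the set of $\alpha$ for which the Lévy distance from $\mathcal H_N(\alpha)$ to $\mathcal G$ tends to zero. If a temporal central limit theorem holds at $\alpha$, then it holds in Kolmogorov distance, by Pólya's theorem. That distance is invariant under affine maps and dominates the Lévy distance, so $\alpha\in E$. If $E$ had positive measure, taking $\rho=1_E/|E|$ would give $\mathcal H_\infty\in\mathcal G$ almost surely, a contradiction. ∎
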